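\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tcolorbox}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\dmax}{d_{\max}}

\begin{document}
\title{Fully Dynamic Densest Subgraph in $\poly(\log\log n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We present a deterministic algorithm that maintains a $(1-\eps)$-approximate densest subgraph under edge insertions and deletions in amortized time $\poly(\log\log n,\eps^{-1})$ per update. The best previous bound was $O(\eps^{-5}\log n)$, so for fixed $\eps$ the dependence on $n$ improves exponentially. The algorithm needs no bound on the density in advance. It also maintains an explicit fractional orientation whose maximum load is within a factor $1+\eps$ of the current optimum.

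A vertex whose load exceeds its threshold moves a small share of each of its edges to the other endpoint. The new ingredient is that the threshold oscillates as a function of the times at which the vertex has done this before. We show that no part of the graph can then remain barely feasible for long, and that the total work is small whatever the density.
\end{abstract}

\section{Introduction}\label{sec:intro}

Large networks change continually, and recomputing their structure after each change is too expensive. A dynamic algorithm instead repairs its previous answer. Once a problem is known to admit polylogarithmic update time, the next question is whether the logarithms are needed at all.

We study this question for the \emph{densest subgraph problem}. In an undirected graph $G=\langle V,E\rangle$, a nonempty set $S\subseteq V$ has density $\rho(S)=|E(S)|/|S|$, where $E(S)$ denotes the edges with both endpoints in $S$. The goal is to find a set whose density is close to
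\[
\rho^*=\max_{\emptyset\ne S\subseteq V}\rho(S).
\]
The problem is a standard tool for finding communities and anomalies in networks. Its dual asks for an orientation of the edges that loads every vertex lightly, and such orientations underlie many dynamic algorithms for sparse graphs.

Dynamic algorithms for the problem usually arrange the vertices in $\Omega(\log n)$ layers, so that a dense set appears wherever the layers stop growing. An update then pays for moving load across the layers. This cost appears even when $\eps$ and $\rho^*$ are constants. We show that it can be avoided.

\subsection{Background and related work}

Goldberg \cite{Gol84} solved the static problem with maximum flows, and Charikar \cite{Cha00} formulated it as a linear program. Bahmani, Goel and Munagala \cite{BGM14} gave a near-linear time approximation scheme, and Grigorescu and Taziki \cite{GT26} recently gave a linear-time one.

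In the fully dynamic setting, Bhattacharya, Henzinger, Nanongkai and Tsourakakis \cite{BHNT15} obtained a $(1/4-\eps)$-approximation in polylogarithmic amortized time. Sawlani and Wang \cite{SW20} reached a $(1-\eps)$-approximation in worst-case time $O(\eps^{-6}\log^4 n)$ by keeping an orientation locally balanced. Chekuri et al.\ \cite{CCH24} improved this to $O(\eps^{-6}\log^3 n\log\rho^*)$ in the worst case and $O(\eps^{-4}\log^2 n\log\rho^*)$ amortized. The best bound known to us is the amortized $O(\eps^{-5}\log n)$ of De Man, Dhulipala, Gowda and Wang \cite{DDGW26}.

The closest work below $\log n$ concerns orientations. Given a promise that the arboricity never exceeds $\alpha$, Brodal and Fagerberg \cite{BF99} maintain out-degree $O(\alpha)$ with $O(\log n)$ amortized flips. Hiken and Wein \cite{HW26} broke this logarithmic barrier, and subsequent papers reached $O(\log\log n)$ \cite{LL26} and iterated logarithmic time \cite{IL26}. These orientation bounds lose a constant factor in the out-degree and rely on the promise. For densest subgraph we can afford neither: the loss must be $1+\eps$, and the algorithm must stay fast when its current guess for the density is slightly wrong. We do not use these results.

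Several of our ideas have precursors. Our firing rule is a fractional form of the reset rule of \cite{BF99}; fractional solutions are tracked with small movement in much greater generality in \cite{BBLS23}. Reorienting an overloaded region statically appears in \cite{KS18}. Our static routine uses the local balance condition of \cite{SW20} in the multiplicative form of \cite{CCH24}. Finally, we apply a dyadic decomposition first to time and then to the heights of the dyadic intervals. This is inspired by the recursion in differentially private algorithms for the interior point problem \cite{BNSV15,CLNSS23}.

\subsection{Our results}

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ there is a deterministic algorithm that maintains a set $S$ with $\rho(S)\ge(1-\eps)\rho^*$ in an initially empty $n$-vertex graph, in amortized time $\poly(\log\log n,\eps^{-1})$ per edge insertion or deletion. It returns a value in $[(1-\eps)\rho^*,\rho^*]$ in $O(1)$ time, and it lists $S$ in $O(|S|)$ time.
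\end{theorem}

The dual solution is explicit as well, and it follows the current density.

\begin{corollary}\label{cor:orient}
Within the same update time one can maintain a fractional orientation with maximum load at most $(1+\eps)\rho^*$, and an integral orientation with maximum out-degree at most $(2+\eps)\rho^*$.
\end{corollary}

Unlike the bound of \cite{SW20}, ours is amortized. We have not optimized the degree of the polynomial, which is large. The proofs are self-contained.

\subsection{Organization}

Section~\ref{sec:prelims} recalls the dual problem and fixes the parameters. Section~\ref{sec:algorithm} describes the algorithm and proves Theorem~\ref{thm:main}, assuming a bound on the number of firings. Section~\ref{sec:firings} proves that bound.

\section{Preliminaries}\label{sec:prelims}

Graphs are simple. We write $(x)_+=\max(x,0)$, and $y(I)=\sum_{t\in I}y(t)$ for a function $y$ and a set $I$. The sum of all values of $y$ is $|y|$.

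\subsection{Parameters}

We prove Theorem~\ref{thm:main} with error $O(\eps)$ and assume $1/n\le\eps\le1/20$. For smaller $\eps$, exact recomputation already takes $\poly(\eps^{-1})$ time. After every $n^2$ updates we restart and reinsert the current edges. It therefore suffices to handle $m\le 2n^2$ updates.

Let $C$ be a large absolute constant; the constants hidden in $O(\cdot)$ in our inequalities do not depend on it. Let $L=2^r$ be the least power of two with $2^L\ge Cn^4$, so that $r=O(\log\log n)$. Put
\[
\Lambda=\lceil C(r/\eps)^4\rceil,\qquad a=\Lambda^3,\qquad b=\Lambda^4,\qquad M=rb,\qquad B=\Lambda^6 .
\]
Our guesses for the density are $\tau_i=(1+\eps)^i/4$ for $i\ge0$, and we set $\sigma_i=(1-3\eps)\tau_i$. We treat real constants as exact. Rounding them to $O(\log n)$ bits affects only lower-order terms.

\subsection{Fractional orientations and duality}

A \emph{fractional orientation} splits each edge $e=uv$ into nonnegative \emph{shares} with $f_e(u)+f_e(v)=1$. The shares of our dynamic algorithm are multiples of $1/\Lambda$. It is convenient to discount them slightly:
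\[
\bar f_e(v)=\Bigl(f_e(v)-\frac1{2\Lambda}\Bigr)_+,\qquad \load(v)=\sum_{e\ni v}\bar f_e(v).
\]
Since $\bar f_e(u)+\bar f_e(v)\ge1-1/\Lambda$, every vector $z\in\mathbb R_{\ge0}^V$ satisfies
\begin{equation}\label{eq:duality}
\Bigl(1-\frac1\Lambda\Bigr)\sum_{uv\in E}\min(z_u,z_v)\le\sum_{v\in V}z_v\load(v).
\end{equation}
This is weak duality for the linear program of \cite{Cha00}. Taking $z$ to be the indicator of a densest set gives $(1-1/\Lambda)\rho^*\le\max_v\load(v)$.

\section{Fully Dynamic Algorithm}\label{sec:algorithm}

\subsection{Intuition and overview}

The algorithm works in \emph{steps}, and at the end of each step every load is at most a threshold. A vertex above its threshold \emph{fires}: it passes $1/\Lambda$ of each of its edges to the other endpoint. We say that it \emph{pays} its discounted share on each of these edges. Every firing thus pays more than the threshold. On the other hand, over any time interval, the payments on an edge are essentially at most the number of firings of either endpoint.

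If the graph never changed, we could bound the payments by applying \eqref{eq:duality} to the vector of firing counts. In a changing graph, \eqref{eq:duality} is available only at one time at a time. We therefore move the firings of each vertex to nearby canonical times. Two vertices whose firings interleave must choose nearly the same times, and a vertex that fires more often must cover the choices of a slower one. Endpoints of dyadic intervals serve well, except when the gaps between firings shrink or grow geometrically. Such a run can last for $\log n$ firings. We handle it by a second dyadic decomposition, on the $O(\log n)$ heights of the intervals, which costs only $\poly(\log\log n)$ per edge.

With constant thresholds this argument bounds the total payment by itself and yields nothing. Indeed, a region whose density is close to the threshold can keep firing without making progress. We therefore let the threshold of a vertex depend on its own past firings, so that it is lower at the canonical times than at typical firing times. The two sides of the inequality then differ by a fixed fraction of the work. Only the boundary terms caused by updates can make up the difference.

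It remains to follow the density. A vertex that fires too often within one step is set aside, and the vertices set aside are reoriented statically. This may raise their \emph{levels}, which determine their thresholds up to the oscillation. A raised vertex claims edges as evidence for its level. When the highest level has lost too much of its evidence, we lower it.

\subsection{Oscillating thresholds}\label{sec:thresholds}

Steps are numbered $0,\dots,2^L-1$. A \emph{cell} of height $j$ is an interval $[k2^j,(k+1)2^j)$ of steps. The cells form a binary tree, and we write $N_0$ and $N_1$ for the left (earlier) and right (later) child of $N$. For a cell $N$ of height $j\ge1$, let $\nu(N)$ be the exponent of the largest power of two dividing $j$, and put
\[
\capa(N)=M-b\,\nu(N).
\]
The root has capacity $0$. Every other cell of positive height has capacity at least $b$.

A \emph{pattern} is a function $y$ from steps to $[0,2\Lambda^2]$. A step $t$ is \emph{active} if $y(t)>0$. A cell $N$ is \emph{heavy} if its \emph{mass} $y(N)$ is at least $B$, and \emph{light} otherwise. Single steps are light.

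\begin{definition}[Buckets]
The \emph{left bucket} of $y$ is defined from the root down. At the root, $q=0$. For a child $N$ of $N'$, let the \emph{input} be $i(N)=\min(y(N'_0),a)$ if $N=N'_1$, and $i(N)=0$ otherwise. Set
\[
p(N)=q(N')+i(N),\qquad q(N)=\min\bigl(p(N),\capa(N)\bigr),
\]
the latter when $N$ has positive height. The \emph{right bucket} is defined in the same way with left and right exchanged.
\end{definition}

In both buckets $p(N)\le M+a\le2M$, and unrolling the recurrence gives
\begin{equation}\label{eq:unroll}
p(N)=\min_{N'\supsetneq N}\Bigl(\capa(N')+\sum_{N\subseteq N''\subsetneq N'}i(N'')\Bigr).
\end{equation}
The \emph{blocks} of a step $t$ are the maximal cells contained in $[0,t)$. They are the left siblings along the path from the root to $t$. For $0\le s\le B$ define
\[
D(s)=24M\cdot\bigl(\ln(s/a)\bigr)_+ ,\qquad D(0)=0 .
\]

\begin{definition}[Depth]
The \emph{depth} $d(t)$ of a pattern at step $t$ is $0$ if no earlier step is active. Otherwise, let $A$ be the last block of $t$ with positive mass.
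\begin{itemize}\itemsep=0pt
\item If $A$ is light, then $d(t)=D(y(A))+p(A')$, where $A'$ is the right sibling of $A$ and $p$ refers to the left bucket.
\item If $A$ is heavy, then $d(t)=D(B)+2M+b\varrho$. Here $\varrho$ is the largest $\nu(N)$ over heavy cells $N\subseteq A$ that contain the last active step before $t$.
\end{itemize}
\end{definition}

The depth at $t$ depends only on steps before $t$. It is at most $\dmax=D(B)+3M=(72\ln\Lambda+3)M$. Put $\kappa=\eps/\dmax$.

Each vertex $v$ has a level $\lev(v)\ge0$, initially $0$, and a pattern $y_v$ that records its firings. With $d_v$ the depth of $y_v$, its \emph{threshold} in step $t$ is
\[
\theta_v(t)=\tau_{\lev(v)}\bigl(1-\kappa d_v(t)\bigr)\in\bigl[(1-\eps)\tau_{\lev(v)},\ \tau_{\lev(v)}\bigr].
\]

\begin{lemma}\label{lem:timers}
All depths can be kept up to date in $O(1)$ amortized time per step, plus $O(r^2)$ amortized time for each pair $(v,t)$ with $y_v(t)>0$.
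\end{lemma}

\begin{proof}
For each vertex keep a stack of its blocks of positive mass. With each block store its height, its mass, and the value of $p$ at its right sibling. Let $t_0$ be the last active step. Let $J$ be the height of the last block on the stack, and $J'$ the height of the one before it, or $L$ if there is none. An active step pushes one block. Blocks merge only when the cell of height $J'$ containing $t_0$ ends, so there are no more merges than pushes. While merging we record the least height $J''$ of a heavy cell containing $t_0$, once there is one.

Between pushes and merges only $J$ changes. The depth depends on $J$ only through the largest power of two dividing an integer in $[J+1,J']$, in the light case, or in $[J'',J]$, in the heavy case. This quantity is monotone in $J$ and changes at most $r+1$ times. The depth and the next relevant height can be computed in $O(r)$ time. Finally, $J$ becomes at least $j$ exactly when the cell of height $j$ containing $t_0$ ends. We keep one list of waiting vertices per height, and process it whenever a cell of that height ends. On average fewer than two cells end per step.
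\end{proof}

\subsection{A static routine}

The following lemma assigns levels to the vertices of a static graph, together with evidence for almost all of them. The small error lets us avoid a logarithmic factor in the time.

\begin{lemma}\label{lem:static}
Let $H$ be a graph with $m_H$ edges and no isolated vertices, and let $0<\eta<1$. In time $m_H\cdot\poly(r,\eps^{-1},\eta^{-1})$ one can compute a fractional orientation $f$ and integers $\lambda(v)\ge0$ such that
\[
\sum_{e\ni v}f_e(v)\le(1-\eps)\tau_{\lambda(v)}\ \text{ for all $v$},\qquad
\sum_{v:\,\lambda(v)\ge1}\Bigl(\sigma_{\lambda(v)}-\sum_{e=uv:\ \lambda(u)\ge\lambda(v)}f_e(v)\Bigr)_+\le\eta m_H .
\]
\end{lemma}

\begin{proof}
Let $k=\lceil4/\eta\rceil$, $\gamma=\eps/(20k)$ and $Q=\lceil100/\gamma\rceil$. Write $\ell_v=\sum_{e\ni v}f_e(v)$, and consider $F=\sum_v\ell_v\ln\ell_v$. Start by giving each edge entirely to an endpoint of smaller degree. Then $F\le F_0:=\sum_{uv}\ln\min(\deg u,\deg v)$. For every orientation, the log-sum inequality gives
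\[
F=\sum_v\ell_v\ln\deg v+\sum_v\ell_v\ln\frac{\ell_v}{\deg v}\ge F_0-m_H\ln2 .
\]

Now make passes over the edges. On reaching $e=uv$ with $f_e(v)>0$, $\ell_v\ge1/16$ and $\ell_v>(1+\gamma)\ell_u$, move $1/Q$ of $e$ from $v$ to $u$. By convexity this decreases $F$ by at least
\[
\frac1Q\ln\frac{\ell_v-1/Q}{\ell_u+1/Q}\ge\frac{\gamma}{3Q}.
\]
Stop after the first pass with at most $\eta m_H/4$ moves. There are $O(Q/(\gamma\eta))$ passes.

Let $R_v$ be the largest value of $\ell_v$ during the last pass. Call $v$ \emph{steady} if $\ell_v\ge(1-\gamma)R_v$ throughout that pass. The moves of the pass change the $\ell_v$ by at most $\eta m_H/(2Q)$ in total. Hence $\sum_v(R_v-\ell_v)$ and the sum of $R_v$ over unsteady vertices are each at most $\eta m_H/4$.

For a shift $s\in\{0,\dots,k-1\}$, let $\lambda_s(v)$ be the least $i\ge0$ with $(1-\eps)\tau_i\ge(1+\eps)^{s/k}R_v$. It can be found by binary search, and it satisfies the first requirement. If $\lambda_s(v)\ge1$, then minimality gives $R_v\ge\sigma_{\lambda_s(v)}\ge1/5$.

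Suppose that $v$ is steady, $R_v\ge1/5$, $f_e(v)>0$, and $e=uv$ was not moved in the last pass. Then $(1-\gamma)R_v\le(1+\gamma)R_u$, so $R_v\le(1+\eps)^{1/k}R_u$. It follows that $\lambda_s(u)<\lambda_s(v)$ for at most one shift $s$. Averaged over $s$, the second sum in the lemma is therefore at most
\[
\sum_v(R_v-\ell_v)+\sum_{v\text{ unsteady}}R_v+\frac{\eta m_H}4+\frac{m_H}k\le\eta m_H .
\]
Return the best shift.
\end{proof}

\subsection{Processing one step}\label{sec:step}

Besides the shares, we maintain \emph{claims} $c_e(v)\ge0$ on the edges $e=uv$, subject to
\begin{equation}\label{eq:claims}
c_e(u)+c_e(v)\le1,\qquad c_e(v)>0\ \Longrightarrow\ \lev(u)\ge\lev(v).
\end{equation}
The \emph{deficit} of $v$ is $\bigl(\sigma_{\lev(v)}-\sum_e c_e(v)\bigr)_+$ if $\lev(v)\ge1$, and $0$ otherwise.

\begin{tcolorbox}
\textsc{Step} number $t$. All vertices start \emph{cold}, and $H$ starts empty.
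\begin{enumerate}\itemsep=2pt
\item While some cold vertex $v$ has $\load(v)>\theta_v(t)$, \emph{fire} $v$:
\begin{enumerate}\itemsep=0pt
\item For each $e=uv$ with $f_e(v)>0$, record a \emph{payment} of $\bar f_e(v)$ on $e$. If $u$ is cold, move $1/\Lambda$ of $e$ from $v$ to $u$.
\item If $v$ has now fired $\Lambda^2$ times in this step, it becomes \emph{hot}. Give each edge from $v$ to a cold vertex entirely to that vertex. Put each edge from $v$ to a hot vertex into $H$.
\end{enumerate}
\item Apply Lemma~\ref{lem:static} to $H$ with $\eta=\Lambda^{-9}$. Use its shares on $H$, rounded to the nearest multiples of $1/\Lambda$.
\item Raise each $v$ with $\lambda(v)>\lev(v)$ to level $\lambda(v)$. It drops its old claims and claims its unrounded share of each edge $uv$ of $H$ with $\lambda(u)\ge\lambda(v)$.
\item Let $y_v(t)$ be the number of firings of $v$, plus $\Lambda$ if $v$ is hot.
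\end{enumerate}
\end{tcolorbox}

The step terminates, and $y_v(t)\le2\Lambda^2$. When $v$ becomes hot, it holds all of each edge to a hot neighbor. So part (b) only needs to inspect the edges on which $v$ has just paid.

\begin{lemma}\label{lem:invariant}
At the end of step $t$, condition \eqref{eq:claims} holds, and $\load(v)\le\theta_v(t)$ for every $v$, using its new level.
\end{lemma}

\begin{proof}
A cold vertex meets its threshold when the loop ends and is unaffected afterwards. A hot vertex holds shares only in $H$. Rounding increases a share by at most $1/(2\Lambda)$, which the discount removes, so its load is at most $(1-\eps)\tau_{\lev(v)}$.

Raising $v$ does not invalidate a claim of a neighbor, and the new claims of $v$ respect the levels. Two new claims on an edge sum to at most one. Suppose a new claim of $v$ met an old claim of a vertex $u$ that was not raised. Then $\lev(u)$ would be at most the old level of $v$, and so $\lev(u)<\lambda(v)\le\lambda(u)\le\lev(u)$, a contradiction.
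\end{proof}

Let $w_e(t)$ be the total payment on $e$ in step $t$. A reinserted edge counts as a new edge.

\begin{lemma}\label{lem:domination}
Each $w_e$ is a pattern. For each endpoint $u$ of $e$ and each interval $I$ of steps, $w_e(I)\le y_u(I)+\Lambda$.
\end{lemma}

\begin{proof}
Let $e=uv$ and $\Phi=\Lambda f_e(v)^2/2\in[0,\Lambda/2]$. We show that the payments in a step plus the change in $\Phi$ are at most $y_u(t)$. The interval bound then follows by summing.

First consider the part of the step in which $u$ is cold. A firing of $v$ decreases $\Phi$ by exactly its payment, and $v$ becoming hot does not increase $\Phi$. If $v$ is cold, a firing of $u$ that pays on $e$ pays $f_e(u)-1/(2\Lambda)$ and increases $\Phi$ by $f_e(v)+1/(2\Lambda)$. These sum to one. If $v$ is hot, a firing of $u$ pays at most one and leaves $\Phi$ unchanged. This proves the claim when $u$ stays cold.

Now apply the same argument to an endpoint that stays cold, or that becomes hot last. No payment is made once both endpoints are hot, so in every step $w_e(t)\le\Lambda^2+\Lambda/2$. Thus $w_e$ is a pattern. If $u$ becomes hot, payments plus the change in $\Phi$ are at most $\Lambda^2+\Lambda=y_u(t)$.
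\end{proof}

\subsection{Overall algorithm}

Let $V_i$ be the set of vertices at level $i$. The \emph{top level} is the largest $i$ with $V_i\neq\emptyset$.

\begin{tcolorbox}
\textsc{Update}.
\begin{enumerate}\itemsep=2pt
\item Give an inserted edge to either endpoint, with no claims. Remove a deleted edge together with its shares and claims. Run \textsc{Step}.
\item While the top level $i$ is positive and the total deficit of $V_i$ exceeds $\eps\sigma_i|V_i|$, lower all of $V_i$ to level $i-1$ and run \textsc{Step}.
\end{enumerate}
\end{tcolorbox}

Lowering the whole top level preserves \eqref{eq:claims}. The next lemma, proved in Section~\ref{sec:firings}, is the core of the analysis. It assumes nothing about the density of the graph.

\begin{lemma}\label{lem:work}
Consider any initial sequence of at most $2^L$ steps. Let $m$ be the number of updates in it, and let $U$ be the total of all increases of the values $\tau_{\lev(v)}$. Then the total payment $W=\sum_e|w_e|$ and the sum $\sum_v|y_v|$ are both $O(\Lambda^7(m+U))$.
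\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:orient}]
\emph{Approximation.} Let $i$ be the top level after an update. If $i=0$, all loads are at most $1/4$, and the graph has no edges. Otherwise, by \eqref{eq:claims}, every edge claimed by a vertex of $V_i$ lies inside $V_i$. These claims total at least $(1-\eps)\sigma_i|V_i|$. Together with Lemma~\ref{lem:invariant} and \eqref{eq:duality}, this gives
\[
(1-4\eps)\tau_i\le\rho(V_i)\le\rho^*\le\frac{\tau_i}{1-1/\Lambda}.
\]
We answer queries with the value $(1-4\eps)\tau_i$ and the set $V_i$. Normalizing the two discounted shares of each edge gives a fractional orientation of maximum load $(1+O(\eps))\rho^*$. Assigning each edge to an endpoint with the larger share at most doubles this load.

\emph{Level changes.} Consider any initial sequence of at most $2^L$ steps, and let $X$ be the total deficit created in it. A deletion creates at most one unit. A step creates at most $\eta$ times the number of edges of $H$. Each edge of $H$ received a payment of at least $1/2$ just before entering $H$. Hence $X\le m+2\eta W$.

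Lowering $V_i$ decreases the target $\sigma_i$ by at least $\eps\sigma_i/2$. Each deficit in $V_i$ is at most $\sigma_i$, so it shrinks to at most $1-\eps/2$ times its value. The total deficit thus falls by at least $\eps^2\sigma_i|V_i|/2$, while $\sum_v\tau_{\lev(v)}$ falls by at most $2\eps\sigma_i|V_i|$. All decreases of the values $\tau_{\lev(v)}$ therefore sum to at most $4X/\eps$. At the end, the sum of $\sigma_{\lev(v)}$ over vertices of positive level is at most their claims plus their deficits, hence at most $m+X$. By Lemma~\ref{lem:work},
\[
U=O\Bigl(\frac{m+X}{\eps}\Bigr)=O\Bigl(\frac m\eps\Bigr)+O\Bigl(\frac{m+U}{\eps\Lambda^2}\Bigr).
\]
So $U=O(m/\eps)$ and $W=O(\Lambda^8m)$.

Lowering a vertex decreases its value $\tau_{\lev(v)}$ by at least $\eps/4$. There are thus $O(m/\eps^2)$ such events, and $O(m/\eps^2)=O(n^4)$ steps. For large $C$ this is less than $2^L$. The steps are never exhausted, and in particular every update terminates.

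\emph{Time.} Each vertex stores the edges on which it has a positive share or claim, its load, and the sum of its claims. Each level stores its vertices and their total deficit. A vertex is compared with its threshold only when its load, level or depth changes. Every payment is at least $1/(2\Lambda)$, so the firings take $O(\Lambda W)$ time. The static calls and the claims take $W\cdot\poly(\Lambda)$ time, and Lemma~\ref{lem:timers} covers the depths. The total is $m\cdot\poly(\Lambda)$, and $\Lambda=\poly(\log\log n,\eps^{-1})$.
\end{proof}

\section{Bounding the Number of Firings}\label{sec:firings}

We first define how the mass of a pattern is moved to canonical times. We then prove two facts about it: it respects the domination of Lemma~\ref{lem:domination}, and it moves mass to steps of greater depth. The construction is used only in the analysis.

\subsection{Deposits}

Each cell $N$ of positive height has three \emph{slots}. A slot $\omega$ has a \emph{stamp} $t(\omega)$, which is a step. A pattern $y$ makes a \emph{deposit} $z_y(\omega)\ge0$ in it, as follows.
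\begin{itemize}\itemsep=2pt
\item The \emph{middle} slot is stamped with the first step of $N_1$. Its deposit is
\[
\bigl(\min(y(N_0),B)+\min(y(N_1),B)-B-a\bigr)_+ .
\]
\item The \emph{left} slot is stamped with the first step of $N$. Its deposit is the overflow $p(N)-q(N)$ of the left bucket if $N$ is heavy and is not the root, and $0$ otherwise.
\item The \emph{right} slot is stamped with the first step after $N$. Its deposit is defined in the same way from the right bucket.
\end{itemize}
If a deposit is positive, then there is an active step before its stamp, and another at or after its stamp.

If the root is light, all deposits vanish. Otherwise the heavy cells form a binary tree. We call its leaves \emph{cores}, and its nodes with two heavy children \emph{forks}. There are at most $|y|/B$ cores, and in time order the cores alternate with the midpoints of the forks. These midpoints divide time into \emph{periods}, one for each core.

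The \emph{left chain} of a core is the path to it from the right child of the preceding fork, or from the root if there is no such fork. Whenever this path moves to a right child, the left sibling is light, and we say that it \emph{hangs} from the chain. The hanging cells tile the part of the period before the core. The \emph{right chain} and its hanging cells are defined symmetrically. Each heavy cell lies on exactly one left chain and one right chain.

The middle deposits are now explicit. A fork receives $B-a$, a core $K$ receives $(y(K)-B-a)_+$, and the parent of a hanging cell of mass $s$ receives $(s-a)_+$. No other cell receives a middle deposit.

A \emph{segment} is a contiguous part $N^1\supset N^2\supset\cdots$ of a chain. Let $A_k$ be the hanging sibling of $N^k$ and $s_k$ its mass, with $s_k=0$ if there is none, and let $i_k=\min(s_k,a)$. Use the bucket on the side of the chain, and write $p_k=p(N^k)$, $q_k=q(N^k)$ and $z_k=p_k-q_k$. At the root take $p_k=0$. Setting $q_0=p_1-i_1\in[0,2M]$, we have
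\begin{equation}\label{eq:bucket}
p_k=q_{k-1}+i_k=q_k+z_k .
\end{equation}
The segment \emph{owns} the steps of its hanging cells, the deposits $z_k$, and the middle deposits $(s_k-a)_+$. Write $Y=\sum_ks_k$, $Y'=\sum_ki_k$ and $\beta=b/r$.

\begin{lemma}\label{lem:segment}
In every segment:
\begin{enumerate}\itemsep=0pt
\item[(a)] $|\sum_kz_k-Y'|\le2M$, so the deposits it owns total $Y\pm2M$;
\item[(b)] at most $r(1+Y'/b)$ of the $z_k$ are positive;
\item[(c)] $\sum_kz_k^2\ge\beta Y'-O(M^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows by summing \eqref{eq:bucket}.

For (b), suppose $z_k>0$, and let $N^k$ have height $j$ and $\nu(N^k)=\nu<r$. Its ancestor of height $j+2^\nu$ has capacity at most $\capa(N^k)-b$. So the inputs at heights in $[j,j+2^\nu)$ sum to more than $b$. For fixed $\nu$ these ranges of heights are disjoint. At most one contains the height of $N^1$, and each of the others uses more than $b$ of $Y'$. Summing over the $r$ values of $\nu$ proves (b).

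For (c), sum $z_k^2\ge2\beta z_k-\beta^2$ over the positive $z_k$, and apply (a) and (b).
\end{proof}

A core and the fork after it receive middle deposits that total the mass of the core, up to $O(a)$. Only the last core has no fork after it. With Lemma~\ref{lem:segment}(a), every pattern therefore satisfies
\begin{equation}\label{eq:mass}
\sum_\omega z_y(\omega)\ge\bigl(1-O(M/B)\bigr)|y|-B .
\end{equation}

\subsection{Deposits of the endpoints cover the payments}

\begin{lemma}\label{lem:cover}
Let $e=uv$, and let $\Omega_e$ be the set of slots whose stamps are steps in which $e$ is present. Then
\[
\sum_{\omega\in\Omega_e}\min\bigl(z_{y_u}(\omega),z_{y_v}(\omega)\bigr)\ge\bigl(1-O(r/\Lambda)\bigr)|w_e|-B .
\]
\end{lemma}

\begin{proof}
Let $w=(1-1/\Lambda)w_e$, and let $y$ be either $y_u$ or $y_v$. By Lemma~\ref{lem:domination}, $w(I)\le y(I)+\Lambda$ for every interval $I$. Moreover, a cell that is heavy for $w$ is heavy for $y$, because its mass under $w_e$ is at least $B+\Lambda$. All positive deposits of $w$ lie in $\Omega_e$. We compare each of them with the deposit of $y$ in the same slot.

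In a middle slot, $z_y\ge z_w-2\Lambda$. If $z_w>0$, both children have $w$-mass greater than $a$, and there are at most $|w|/a$ such cells. The total loss is at most $2\Lambda|w|/a$.

Now consider the left slot of a cell $N$ that is heavy for $w$; right slots are symmetric. Choose an ancestor $N'$ that attains the minimum in \eqref{eq:unroll} for $y$. The left siblings along the path from $N'$ to $N$ tile an interval, and their inputs under $y$ total at most $2M$. At most $2M/a$ of them therefore have $y$-mass greater than $a$. On each of these, the input of $y$ is $a$, which is at least the input of $w$. The remaining siblings form at most $2M/a+1$ intervals. On each such interval the input of $w$ exceeds that of $y$ by at most $\Lambda$. Using the same $N'$ in \eqref{eq:unroll} for $w$ gives
\[
p_w(N)\le p_y(N)+\Lambda(2M/a+1)\le p_y(N)+a .
\]
Hence $z_y\ge z_w-a$ in this slot. By Lemma~\ref{lem:segment}(b), $w$ has at most $2r|w|/B+r|w|/b$ positive left and right deposits. The total loss in these slots is $O(r/\Lambda)|w|$.

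These bounds hold for both endpoints at once. The lemma follows from \eqref{eq:mass} applied to $w$.
\end{proof}

\subsection{Deposits are made at lower thresholds}

Put
\[
g=\frac{\kappa\beta}5=\frac{\eps}{5r^2(72\ln\Lambda+3)} .
\]
For large $C$, this exceeds $r/\Lambda$ by an arbitrarily large constant factor.

\begin{lemma}\label{lem:gain}
For every pattern $y$, with depth $d$, and every interval $I$ of steps,
\[
\sum_{t\in I}y(t)\bigl(1-\kappa d(t)\bigr)-\sum_{\omega:\ t(\omega)\in I}z_y(\omega)\bigl(1-\kappa d(t(\omega))\bigr)\ge g\,y(I)-O(B).
\]
\end{lemma}

\begin{proof}
The claim is immediate if the root is light. Otherwise, define the \emph{surplus} of a collection of steps and deposits as
\[
\sum_\omega z_y(\omega)\,d(t(\omega))-\sum_ty(t)\,d(t).
\]
We call $y(t)d(t)$ the \emph{cost} of step $t$. We bound the surplus of segments and cores, and then assemble them.

We use two facts repeatedly. First, let $A$ be a light cell of mass $s$. Its first active step has mass at most $2\Lambda^2$. At each later active step $t$ of $A$, the last block of positive mass lies inside $A$ and has mass at most $y(A\cap[0,t))$. Since $D$ is nondecreasing, the terms $D(\cdot)$ contribute at most
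\begin{equation}\label{eq:inside}
\int_{s'}^sD(u)\,du\le\int_0^sD(u)\,du=sD(s)-24M(s-a)_+
\end{equation}
to the cost of these later steps, where $s'$ is the mass of the first active step. Second, for $a\le s\le B$ put
\[
\Gamma(s)=\int_a^s\bigl(D(s)-D(u)\bigr)du=24M\bigl(s-a-a\ln(s/a)\bigr),
\]
and put $\Gamma(s)=0$ for $s<a$. Then $\Gamma\ge0$, and $\Gamma(s)\ge3Ms$ for $s\ge2a$.

\medskip\noindent\emph{A segment of a left chain.}
A positive deposit $z_k$ is made at depth at least $p_k$. Indeed, if the last block of positive mass is heavy, the depth is at least $2M$. If it is light, the depth includes the content of the bucket just after its last input, which is at least $p_k$. A positive middle deposit $(s_k-a)_+$ is made at depth $D(s_k)+p_k$.

At the active steps of $A_k$ other than the first, the bucket term of the depth is at most $p_k+\min(s_k,2M)$. At the first active step of $A_k$, let $A_j$ be the preceding hanging cell of positive mass. The depth there is
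\[
D(s_j)+p_j\le D(s_j)+p_k+(z_j+\dots+z_{k-1}).
\]
Each $D(s_j)$ and each $z_j$ occurs in at most one such bound. As $D(s)\le24Ms/a$, these extra terms cost at most $O(ra)Y+O(\Lambda^2M)$ in total. The first hanging cell of positive mass has no such $A_j$ in the segment, and its first active step costs at most $2\Lambda^2\dmax$. By \eqref{eq:inside}, the surplus of the segment is at least
\[
\sum_k(z_k-i_k)p_k+\sum_k\bigl(\Gamma(s_k)-s_k\min(s_k,2M)\bigr)-O(ra)Y-O(M\dmax).
\]
Equation \eqref{eq:bucket} gives
\[
(z_k-i_k)p_k=\tfrac12\bigl(q_{k-1}^2-q_k^2\bigr)+\tfrac12z_k^2-\tfrac12i_k^2 .
\]
We have $\sum_ki_k^2\le aY$. A term of the second sum is at least $-2as_k$ if $s_k<2a$, and at least $Ms_k$ otherwise. By Lemma~\ref{lem:segment}(c), the surplus is at least
\begin{equation}\label{eq:surplus}
\frac\beta2Y'+M\sum_{k:\,s_k\ge2a}s_k-O(ra)Y-O(M\dmax)\ \ge\ \frac\beta5Y-O(M\dmax).
\end{equation}
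The last inequality uses $i_k\ge s_k/2$ for $s_k<2a$, and $\beta=\Lambda a/r\ge Cra$.

\medskip\noindent\emph{A segment of a right chain.}
Write $d_0=D(B)+2M$. At the stamp of a positive deposit $z_k$, the last block contains the heavy cell $N^k$, and $N^k$ contains the last active step. The depth is therefore at least $d_0+b\nu(N^k)=d_0+M-q_k$. A positive middle deposit $(s_k-a)_+$ is made at depth at least $d_0$.

The first active step of $A_k$ has depth $d_0+b\varrho_k$, where $\varrho_k$ is the value of $\varrho$ for the block $N^k$. Its mass is at most $i_k\le a$. The later active steps of $A_k$ have bucket term at most $2M$. By \eqref{eq:inside}, all steps of $A_k$ together cost at most
\[
s_kd_0+i_kb\varrho_k-\Gamma(s_k).
\]
Let $A_{j+1}$, with $j\ge k$, be the next hanging cell of positive mass down the segment. The heavy cells inside $N^k$ that contain its last active step are exactly $N^k,\dots,N^j$. No input arrives after $i_k$ along these cells, so
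\[
b\varrho_k\le M-q_j=M-p_k+(z_k+\dots+z_j).
\]
Each $z_j$ occurs in at most one such bound. The lowest hanging cell of positive mass has no such successor, and accounts for an error of $O(aM)$. By Lemma~\ref{lem:segment}(a), the surplus is at least
\begin{align*}
&\sum_kz_k(d_0+M-q_k)-\sum_ki_k(d_0+M-p_k)-a\sum_kz_k+\sum_k\Gamma(s_k)-O(aM)\\
&\qquad\ge\sum_k(i_kp_k-z_kq_k)+\sum_k\Gamma(s_k)-aY-O(M\dmax).
\end{align*}
This time \eqref{eq:bucket} gives
\[
i_kp_k-z_kq_k=\tfrac12\bigl(q_k^2-q_{k-1}^2\bigr)+\tfrac12z_k^2+\tfrac12i_k^2 .
\]
So the bound \eqref{eq:surplus} holds here too.

\medskip\noindent\emph{A core and the fork after it.}
Let the children of the core $K$ have masses $s_0,s_1<B$. The middle deposit of $K$ is at least $s_0+s_1-B-a$ and is made at depth at least $D(s_0)$. The fork receives $B-a$ at depth at least $D(B)$. These two deposits contribute at least
\[
(s_0+s_1-B)D(s_0)+B\,D(B)-2a\dmax\ge s_0D(s_0)+s_1D(s_1)-2a\dmax .
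\]
By \eqref{eq:inside}, the steps of $K$ cost at most
\[
s_0D(s_0)+s_1D(s_1)-24My(K)+2My(K)+O(a\dmax).
\]
The surplus is thus at least $22My(K)-O(a\dmax)$.

\medskip\noindent\emph{Assembling the periods.}
For any collection of steps and deposits, the expression on the left of the lemma equals $\kappa$ times the surplus, plus the mass of the steps, minus the total of the deposits. Recall that $\kappa\dmax\le1$. By Lemma~\ref{lem:segment}(a) and \eqref{eq:surplus}, a segment contributes at least $gY-O(M)$. A core $K$ with its fork contributes at least $22\kappa My(K)-O(a)$.

Consider a whole period, consisting of its two chains, its core and the following fork. Since $y(K)\ge B$ and $\kappa B\ge C$, the core absorbs the $O(M)$ errors. The period therefore contributes at least $g$ times its mass.

Order the steps and deposits by time, placing a deposit just before the step that is its stamp. Deposits with equal stamps can be ordered so that every period and every segment is contiguous. Then $I$ consists of whole periods and at most two partial ones; we count the last period, which has no fork, as partial. A partial period consists of at most two segments, together with steps and deposits of total mass $O(B)$. It contributes at least $g$ times its mass minus $O(B)$. Summing proves the lemma.
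\end{proof}

\subsection{The total payment}

\begin{proof}[Proof of Lemma~\ref{lem:work}]
Extend all patterns by zero beyond the steps under consideration. Let $\tau_v(t)$ and $\theta_v(t)=\tau_v(t)(1-\kappa d_v(t))$ refer to the level of $v$ at the end of step $t$. Define
\[
P=\sum_{v,t}y_v(t)\tau_v(t),\qquad
\Theta_y=\sum_{v,t}y_v(t)\theta_v(t),\qquad
\Theta_z=\sum_{v,\omega}z_{y_v}(\omega)\,\theta_v(t(\omega)).
\]
Note that $\Theta_y\le P$. We prove three inequalities.

First, each firing pays more than the threshold in force at that moment. The actual firings make up at least a $1-1/\Lambda$ fraction of $y_v(t)\le2\Lambda^2$. Allowing for levels raised at the end of the step,
\begin{equation}\label{eq:one}
W\ge(1-1/\Lambda)\Theta_y-2\Lambda^2U .
\end{equation}

Second, for each slot $\omega$ with a positive deposit, apply \eqref{eq:duality} to the vector $(z_{y_v}(\omega))_v$ and the orientation at the end of step $t(\omega)$. By Lemma~\ref{lem:invariant}, its loads are at most the thresholds. Sum over the slots, and apply Lemma~\ref{lem:cover} to each of the at most $m$ edges. This gives
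\begin{equation}\label{eq:two}
\bigl(1-O(r/\Lambda)\bigr)W\le\Theta_z+Bm .
\end{equation}

Third, decompose the function $t\mapsto\tau_v(t)$ into its level sets. This writes it as a nonnegative combination of indicators of intervals. The coefficients sum to at most $\tau_0$ plus the total increase at $v$. At most $2m$ vertices ever fire, and the others contribute nothing. Applying Lemma~\ref{lem:gain} to each interval yields
\begin{equation}\label{eq:three}
\Theta_z\le\Theta_y-gP+O\bigl(B(m+U)\bigr).
\end{equation}

Combining \eqref{eq:one}, \eqref{eq:two} and \eqref{eq:three}, we obtain
\[
gP\le O(r/\Lambda)P+O\bigl(B(m+U)\bigr).
\]
For large $C$, the first term on the right is at most $gP/2$, and $1/g\le\Lambda$. Hence $P=O(\Lambda^7(m+U))$. The bound on $W$ follows from \eqref{eq:two} and \eqref{eq:three}. Finally, $\sum_v|y_v|\le4P$, because $\tau_v(t)\ge1/4$.
\end{proof}

\end{document}
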